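\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tolaw}{\stackrel{\mathcal L}{\longrightarrow}}
\newcommand{\Proof}{\noindent{\bf Proof }}
\newcommand{\qed}{\hfill$\square$\bigskip}

\begin{document}

\title{A CLT for the linking number\\ of random polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be independent equilateral random polygons in $R^3$ with $n$ edges, based at the origin. Let $\Lk_n$ be the linking number of $X$ and $Y+z_n$, where $z_n/\sqrt n\to z$. Then
\[
\frac{\Lk_n}{n^{1/4}}\tolaw\Big(\frac{47}{180\pi}\Big)^{1/2}\sqrt{\alpha(z)}\;\eta ,
\]
where $\alpha(z)$ is the intersection local time of the two limiting Brownian loops and $\eta$ is an independent standard normal variable. When $z_n$ is constant a local limit theorem holds, and
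\[
P(\Lk_n=0)\sim\Big(\frac{90}{47}\Big)^{1/2}E\big(\alpha(0)^{-1/2}\big)\,n^{-1/4}.
\]
When $z\ne0$, conditioning on $\Lk_n=0$ forces the limiting loops to avoid each other. The writhe of $X$ is asymptotically normal on the scale $\sqrt n$.
\end{abstract}

\section{Introduction}

In \cite{CLMR} Chen, Li, Marcus and Rosen show that the local times $L,\widetilde L$ of two independent linear Brownian motions satisfy
\begin{equation}\label{clmr}
h^{-3/2}\int(L_s^{x+h}-L_s^x)(\widetilde L_t^{x+h}-\widetilde L_t^x)\,dx
\tolaw\Big(\frac{32}{3}\int L_s^x\widetilde L_t^x\,dx\Big)^{1/2}\eta
\end{equation}
as $h\to0$. The left side is a bilinear functional of two paths, with a kernel of mean zero. Its moments are sums over multigraphs, and the only graphs that count in the limit are those whose cycles all have order two. Each such cycle records one meeting of the paths. This explains why the limit is normal, with the intersection local time as its variance.

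In this paper we apply this idea to a topological functional of two paths, Gauss's integral
\begin{equation}\label{gauss}
G(\beta,\beta')=\frac1{4\pi}\int_\beta\int_{\beta'}\frac{(x-y)\cdot(dx\times dy)}{|x-y|^3}.
\end{equation}
When $\beta$ and $\beta'$ are disjoint closed curves in $R^3$ this is their linking number $\Lk(\beta,\beta')$.

The problem of finding the law of the linking number of two long ideal ring polymers goes back to Edwards \cite{Ed}. Second moments for curves in a uniformly random relative position were computed in \cite{Pohl,CB,Dup}. Scaling arguments and simulations in \cite{Marko} indicate that for tethered rings with $n$ edges the linking number has order $n^{1/4}$; see also the simulations in \cite{PML}. A limit law is known in the Petaluma model \cite{EHLN}, and variance estimates are known for polygons with independent vertices in a cube \cite{Ars}. Neither model is a random walk. To our knowledge no limit law was known for the standard model of a ring polymer, which we now define. A survey of the subject is given in \cite{EZ}.

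Let $\xi_1,\xi_2,\ldots$ be independent and uniform on the unit sphere of $R^3$, and set $S_k=\xi_1+\cdots+\xi_k$. The {\em equilateral random polygon} with $n$ edges is the path through $S_0,\ldots,S_n$, interpolated linearly and conditioned on $S_n=0$. Its law is invariant under rotations, reversal, and cyclic shifts of the edges. Let $X,Y$ be two independent copies. Let $z_n\ne0$ and $z_n/\sqrt n\to z$. By rotation invariance $X$ and $Y+z_n$ are almost surely disjoint, and we set
\[
\Lk_n=\Lk(X,Y+z_n).
\]

For any path we write $X^{(n)}_t=X_{nt}/\sqrt n$. All our Brownian motions have covariance $tI/3$ at time $t$. Let $W,W'$ be independent Brownian bridges from $0$ to $0$ of duration one. Their intersection local time is
\begin{equation}\label{alpha}
\alpha(z)=\lim_{\epsilon\to0}\int_0^1\!\int_0^1f_\epsilon(W_s-W'_t-z)\,ds\,dt,
\end{equation}
where $f_\epsilon(x)=\epsilon^{-3}f(x/\epsilon)$ and $f$ is a continuous probability density with compact support. For Brownian motions such limits exist in $L^2$ over every bounded time rectangle, and are $L^2$ continuous in $z$; see \cite{GHR,Chen}. They exist for bridges because each half of a bridge has a bounded density with respect to Brownian motion. Let $\eta=N(0,1)$ be independent of $(W,W')$, and let
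\[
\sigma^2=\frac{47}{180\pi}.
\]

\begin{theorem}\label{t1}
As $n\to\infty$,
\begin{equation}\label{main}
\Big(X^{(n)},Y^{(n)},\frac{\Lk_n}{n^{1/4}}\Big)\tolaw\Big(W,W',\sigma\sqrt{\alpha(z)}\;\eta\Big),
\end{equation}
and all moments of $\Lk_n/n^{1/4}$ converge to those of the limit. In particular, when $z=0$,
\begin{equation}\label{second}
E(\Lk_n^2)\sim\frac{47\sqrt3}{60\,\pi^{3/2}}\,\sqrt n .
\end{equation}
\end{theorem}

The linking number of two ring polymers is fixed when they are formed. For this reason one also wants the probability of a single value, and the shape of the rings given that value. The next two theorems give both, for tethered rings and for rings based at a macroscopic distance.

\begin{theorem}\label{t2}
Suppose that $z_n=z_0\neq0$ for all $n$, and write $\alpha=\alpha(0)$. Then $E(\alpha^{-1/2})<\infty$. For every bounded Lipschitz function $\Phi$ of a pair of paths,
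\begin{equation}\label{llt}
n^{1/4}E\big(\Phi(X^{(n)},Y^{(n)});\,\Lk_n=k\big)
-E\Big(\Phi(W,W')\frac{e^{-k^2/(2\sigma^2\alpha\sqrt n)}}{\sqrt{2\pi\sigma^2\alpha}}\Big)\to0
\end{equation}
uniformly in $k\in Z$.
\end{theorem}

Thus $P(\Lk_n=0)\sim(90/47)^{1/2}E(\alpha^{-1/2})n^{-1/4}$. Given $\Lk_n=0$, the rescaled polygons converge to two Brownian loops whose law is weighted by $\alpha^{-1/2}$.

Let $\mathcal D_k(z)$ be the event that the loops $W$ and $W'+z$ are disjoint and have linking number $k$. It is clear that $P(\mathcal D_0(z))>0$ when $z\ne0$.

\begin{theorem}\label{t3}
Suppose that $z\ne0$. For each $k\in Z$ and each bounded continuous $\Phi$,
\begin{equation}\label{excl}
E\big(\Phi(X^{(n)},Y^{(n)});\,\Lk_n=k\big)\to E\big(\Phi(W,W');\,\mathcal D_k(z)\big).
\end{equation}
Furthermore
\begin{equation}\label{virial}
n^{-3/2}\int P\big(\Lk(X,Y+x)\ne0\big)\,dx\to\int P\big(\mathcal D_0(z)^c\big)\,dz\in(0,\infty).
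\end{equation}
\end{theorem}

So two rings with no excluded volume, conditioned only to have linking number zero, become mutually avoiding in the limit. This is a rigorous form, for the linking number, of the topological repulsion between rings predicted in \cite{FLV,dC}.

Our last result concerns the writhe $\Wr_n=G(X,X)$. Let $\tau^2=4\sum_{k\ge3}EG(e_1,e_k)^2$, where $e_k$ is the $k$-th edge of the unconditioned walk.

\begin{theorem}\label{t4}
We have $0<\tau<\infty$ and $\Wr_n/\sqrt n\tolaw\tau\eta$. Also $E|\Wr_n|\sim\tau\sqrt{2n/\pi}$.
\end{theorem}

The closest results in the probability literature are for continuous processes. Limits of the same type as (\ref{clmr}) are obtained in \cite{WY} for two Wiener sausages, and in \cite{NX} for integrable functions of two fractional Brownian motions. The kernel in (\ref{gauss}) is not integrable, and it depends on the directions of the paths. The linking of one Brownian path with fixed curves is studied in \cite{LGY}. Yor \cite[Chapter 7]{Yor} proves a central limit theorem for a truncated self-linking integral of Brownian motion, and Theorem \ref{t4} is its counterpart for polygons.

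In Section \ref{s2} we derive Theorem \ref{t1} from Lemmas \ref{mom}--\ref{rest}, which concern unconditioned walks. Section \ref{s3} contains the estimates used throughout, and the proof of Lemma \ref{mom}. Lemmas \ref{two} and \ref{rest} are proved in Section \ref{s4}. In Section \ref{s5} we reduce Theorem \ref{t2} to a bound on characteristic functions, Lemma \ref{char}, which is proved in Section \ref{s6}. Theorems \ref{t3} and \ref{t4} are proved in Sections \ref{s7} and \ref{s8}. The constants are computed in Section \ref{s9}.

From \cite{CLMR} we take the principle that only cycles of order two contribute, and the use of Kac's moment formula together with the Cauchy--Schwarz inequality. We cannot conclude, as is done there, by the method of moments. In $R^3$ the $k$-th moment of intersection local time grows like $(k!)^{3/2}$, see \cite{Chen}, and Carleman's criterion is not available for the limit. Instead we note that (\ref{gauss}) changes sign under reflections, which makes it an exact martingale in the steps of either walk. It is then enough to examine the cycles in its quadratic variation. The possibility of a martingale proof of (\ref{clmr}) is mentioned in \cite{CLMR}.

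\section{Proof of Theorem \ref{t1}}\label{s2}

Let $S,S'$ be independent unconditioned walks with steps $\xi_i,\xi'_j$. Let $G_{ij}$ be the Gauss integral of the $i$-th edge of $S$ and the $j$-th edge of $S'+z_n$. The theorem follows from the next two lemmas.

\begin{lemma}\label{mom}
The variables $G_{ij}$ are orthogonal in $L^2$, and $EG_{ij}^2\le C(i+j)^{-3/2}$. For every integer $p\ge1$ and all $k,k'\le n$,
\begin{equation}\label{mombound}
E\Big(\sum_{i\le k}\sum_{j\le k'}G_{ij}\Big)^{2p}\le C_p\,n^{p/2}.
\end{equation}
\end{lemma}

Fix $0<\delta<1/4$. Let $I$ and $J$ be the sets of integers in $(\delta n,(1-\delta)n]$ and $(0,(1-\delta)n]$ respectively. Let $B,B'$ be independent Brownian motions, and define $\alpha_\delta$ as in (\ref{alpha}), for $B,B'$ and the rectangle $[\delta,1-\delta]\times[0,1-\delta]$.

\begin{lemma}\label{clt}
With the paths restricted to $[0,1-\delta]$, and $\eta$ independent of $(B,B')$,
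\[
\Big(S^{(n)},S'^{(n)},n^{-1/4}\sum_{I\times J}G_{ij}\Big)\tolaw\big(B,B',\sigma\sqrt{\alpha_\delta}\;\eta\big).
\]
\end{lemma}

\noindent{\bf Proof of Theorem \ref{t1} }
Let $p_k$ be the density of $S_k$ and $q_t$ that of $B_t$. For $k\le n-4$, the law of the first $k$ edges of the polygon has density
\begin{equation}\label{rn}
p_{n-k}(S_k)/p_n(0)
\end{equation}
with respect to that of the walk. Take $k=\lceil(1-\delta)n\rceil$. By (\ref{local}) below, (\ref{rn}) differs from $q_\delta(S_k/\sqrt n)/q_1(0)$ by a quantity that tends to zero uniformly. The function $q_\delta(\cdot)/q_1(0)$ is bounded and continuous. Evaluated at $B_{1-\delta}$, it is the density of the bridge with respect to Brownian motion on $[0,1-\delta]$. Therefore Lemma \ref{clt} also holds with polygons in place of walks and bridges in place of Brownian motions.

Now cut each polygon into two halves and read the second half backwards. This splits $\Lk_n$ into four sums. By Lemma \ref{walk}(iii), the law of each is, up to sign, at most a constant times the law of a sum as in (\ref{mombound}). Hence $\Lk_n/n^{1/4}$ is bounded in every $L^p$. The same comparison shows that $X^{(n)}$ and $Y^{(n)}$ are tight.

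In each of the four sums, the terms that do not come from $I\times J$ have $\min(i,j)\le\delta n+1$. By Lemma \ref{mom} their total has second moment at most
\[
C\sum_{i\le\delta n+1}\sum_{j\ge1}(i+j)^{-3/2}\le C\sqrt{\delta n+1},
\]
with $C$ independent of $\delta$. Finally, the intersection local time of the bridges on $[\delta,1-\delta]\times[0,1-\delta]$ converges to $\alpha(z)$ in $L^1$ as $\delta\to0$. Letting $\delta\to0$ we obtain (\ref{main}), and the $L^p$ bounds give the convergence of moments. The constant in (\ref{second}) is $\sigma^2E\alpha(0)$, which is computed in Section \ref{s9}.\qed

For $i\in I$ set
\[
D_i=\sum_{j\in J}G_{ij}.
\]
By (\ref{centre}) below, $D_i$ has mean zero given $S'$ and $\xi_1,\ldots,\xi_{i-1}$. Think of $G_{ij}$ as an edge joining $i$ to $j$. The terms $G_{ij}^2$ in $\sum_iD_i^2$ are the cycles of order two. The next lemma gives their limit, and the one after it shows that nothing else contributes. In both lemmas the constants may depend on $\delta$.

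\begin{lemma}\label{two}
$\big(S^{(n)},S'^{(n)},n^{-1/2}\sum_{I\times J}G_{ij}^2\big)\tolaw(B,B',\sigma^2\alpha_\delta)$.
\end{lemma}

\begin{lemma}\label{rest}
For all large $n$,
\begin{gather}
E\Big(\sum_{I}D_i^2-\sum_{I\times J}G_{ij}^2\Big)^2\le C\sqrt n\log n,\label{r1}\\
\sum_IED_i^4\le C\sqrt n,\qquad\sum_IE|D_i|\le Cn^{2/3}.\label{r2}
\end{gather}
\end{lemma}

\noindent{\bf Proof of Lemma \ref{clt} }
We use McLeish's products \cite{McL}. Let $d_i=D_i/n^{1/4}$ for $i\in I$ and $d_i=0$ otherwise. By the last two lemmas, $\sum d_i^2$ converges to $\sigma^2\alpha_\delta$ jointly with the paths, and $E\max_id_i^4\to0$.

Fix $\lambda\in R$, $K>0$ and a step function $h:[0,1-\delta]\to R^3$. For $i\in J$ set
\[
\bar d_i=d_i1_{\{\sum_{k<i}d_k^2\le K\}},\qquad b_i=h(i/n)\cdot\xi_i/\sqrt n,
\]
\[
\Pi_i=\prod_{k\le i}(1+\ii\lambda\bar d_k),\qquad H_i=\prod_{k\le i}(1+\ii b_k).
\]
Write $\Pi_*$ and $H_*$ for the final products. The $H_i$ are uniformly bounded, and
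\begin{equation}\label{ui}
|\Pi_*|^2\le e^{\lambda^2K}\big(1+\lambda^2\max_id_i^2\big).
\end{equation}
Moreover $|\Pi_{i-1}|^2\le e^{\lambda^2K}$ whenever $\bar d_i\ne0$.

Let $\Psi$ be a bounded continuous function of $S'^{(n)}$. Both $\bar d_i$ and $b_i$ have conditional mean zero, so telescoping and (\ref{r2}) give
\begin{equation}\label{tele}
\begin{split}
|E(\Psi\Pi_*H_*)-E\Psi|&=\Big|\lambda\sum_iE(\Psi\Pi_{i-1}H_{i-1}\bar d_ib_i)\Big|\\
&\le Cn^{-3/4}\sum_IE|D_i|\le Cn^{-1/12}.
\end{split}
\end{equation}
Since $\log(1+\ii x)=\ii x+x^2/2+O(|x|^3)$, the law of large numbers shows that $H_*-\exp(\ii\sum b_i+\frac16\int|h|^2)\to0$ in probability.

Take any subsequence along which $(S^{(n)},S'^{(n)},\sum d_i,\sum d_i^2,\Pi_*)$ converges in law, say to $(B,B',M,\sigma^2\alpha_\delta,\Pi)$. By (\ref{ui}) and (\ref{tele}),
\[
E\big(\Pi\,\Psi(B')e^{\ii\int h\cdot dB}\big)=e^{-\frac16\int|h|^2}E\Psi(B')=E\big(\Psi(B')e^{\ii\int h\cdot dB}\big).
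\]
This holds for all $h$ and $\Psi$, so $E(\Pi\mid B,B')=1$. The event $\{\sigma^2\alpha_\delta<K\}$ is determined by $(B,B')$. On it, the same expansion of the logarithm gives $\Pi=\exp(\ii\lambda M+\lambda^2\sigma^2\alpha_\delta/2)$. Hence
\[
E(e^{\ii\lambda M}\mid B,B')=e^{-\lambda^2\sigma^2\alpha_\delta/2}
\]
on this event. Since $K$ and $\lambda$ are arbitrary, this identifies every subsequential limit.\qed

\section{Estimates for the Gauss kernel and the random walk}\label{s3}

For unit vectors $a,b$, the Gauss integral of the segments $[x,x+a]$ and $[0,b]$ is
\[
g(x,a,b)=\frac1{4\pi}\int_0^1\!\int_0^1\frac{x\cdot(a\times b)}{|x+sa-tb|^3}\,ds\,dt.
\]
We take it to be zero when $x\cdot(a\times b)=0$. Thus
\[
G_{ij}=g(x_{ij},\xi_i,\xi_j'),\qquad x_{ij}=S_{i-1}-S'_{j-1}-z_n.
\]
Let $\phi(x)=(1+|x|)^{-2}$. Note that $\phi^2$ is integrable, although $\phi$ is not.

\begin{lemma}\label{kernel}
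For all $x$ and all unit vectors $a,b$,
\begin{gather}
|g(x,a,b)|\le C\phi(x),\label{size}\\
Eg(x,\xi_1,b)=Eg(x,a,\xi_1)=0.\label{centre}
\end{gather}
In addition
\begin{equation}\label{sigma}
\int Eg(x,\xi_1,\xi_2)^2\,dx=\sigma^2 .
\end{equation}
\end{lemma}

\Proof The number $4\pi|g|$ is the solid angle subtended at the origin by the parallelogram $\{x+sa-tb\}$. Hence $|g|\le1/2$. For $|x|\ge3$, (\ref{size}) is immediate from the definition.

Reflect $a$ in a plane through the origin that contains $x$ and $b$. This preserves the uniform law on the sphere and changes the sign of $g$. The same argument applies to $b$, and we get (\ref{centre}). The integral (\ref{sigma}) is evaluated in Section \ref{s9}.\qed

The characteristic function of $\xi_1$ is $\sin|\lambda|/|\lambda|$, and its fourth power is integrable. So for $k\ge4$ the density $p_k$ is bounded and continuous, and the local limit theorem for densities gives
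\begin{equation}\label{local}
\sup_x|k^{3/2}p_k(x\sqrt k)-q_1(x)|\to0 .
\end{equation}
In particular $p_k\le Ck^{-3/2}$. Since $p_2(x)=1/(8\pi|x|)$ for $|x|<2$, we also have $p_k(x)>0$ for $|x|<k$.

\begin{lemma}\label{walk}
(i) For $F\ge0$ and $k\ge0$,
\begin{equation}\label{heat}
EF(S_k)\le C(1+k)^{-3/2}\big(\|F\|_1+\|F\|_\infty\big).
\end{equation}
(ii) For all $x$,
\begin{gather}
\sum_{k\ge0}E\phi^2(x+S_k)\le C(1+|x|)^{-1},\label{green1}\\
\sum_{k\ge0}E(1+|x+S_k|)^{-5/2}\le C(1+|x|)^{-1/2}.\label{green2}
\end{gather}
(iii) For $n\ge16$ and $k\le3n/4$, the law of any $k$ consecutive edges of the polygon, read in either direction, is at most $C$ times the law of $(\xi_1,\ldots,\xi_k)$. Consequently $E\max_i|X_i|^4\le Cn^2$.
\end{lemma}

\Proof Part (i) follows from the bound on $p_k$. The function $\min(1,2/|y|)$ is superharmonic. Hence the walk enters the ball of radius $2$ about $x$ with probability at most $2/|x|$. By (i), the expected number of later visits is bounded. Therefore
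\[
\sum_kP(|S_k-x|\le2)\le C(1+|x|)^{-1}.
\]
Summing over unit cubes gives (ii). Part (iii) follows from (\ref{rn}), (\ref{local}), the symmetries of the polygon and Doob's inequality.\qed

For $a\in Z^3$ let $\ell(a)$ be the number of $0\le i<n$ with $S_i\in a+[0,1)^3$. Define $\ell'$ in the same way from $S'$, and set $u_n(a)=\sum_{k\le n}P(|S_k-a|\le2)$. Ordering the times and applying the Markov property gives Kac's moment formula in the form of an inequality:
\begin{equation}\label{kac}
E\prod_{r=1}^p\ell(a_r)\le\sum_\pi\prod_{r=1}^pu_n(a_{\pi(r)}-a_{\pi(r-1)}).
\end{equation}
Here $\pi$ runs over the permutations of $\{1,\ldots,p\}$, and $a_{\pi(0)}=0$.

\bigskip
\noindent{\bf Proof of Lemma \ref{mom} }
By (\ref{centre}), the $G_{ij}$ are martingale differences in $i$ given $S'$, and in $j$ given $S$. This gives the orthogonality. The bound on $EG_{ij}^2$ follows from (\ref{size}) and (\ref{heat}).

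Burkholder's inequality states that $E|\sum v_k|^{2p}\le C_pE(\sum|v_k|^2)^p$ for martingale differences $v_k$ with values in any Hilbert space \cite{Bur}. Apply it first to the sum over $i$. Then apply it to the sum over $j$ of the vectors $(G_{ij})_{i\le k}$. We find that the left side of (\ref{mombound}) is at most $C_pEQ^p$, where
\[
Q=\sum_{i,j\le n}\phi^2(x_{ij})\le C\sum_{c\in Z^3}\phi^2(c-z_n)\sum_{a\in Z^3}\ell(a)\ell'(a-c).
\]
By independence, the Cauchy--Schwarz inequality and (\ref{kac}), for every $c$
\[
E\Big(\sum_a\ell(a)\ell'(a-c)\Big)^p\le\sum_{a_1,\ldots,a_p}\Big(E\prod_r\ell(a_r)\Big)^2\le(p!)^2\Big(\sum_au_n(a)^2\Big)^p.
\]
By (\ref{heat}),
\[
\sum_au_n(a)^2\le C\sum_{k,k'\le n}P(|S_{k+k'}|\le4)\le C\sqrt n .
\]
Minkowski's inequality now gives $EQ^p\le C_pn^{p/2}$.\qed

\section{Proofs of Lemmas \ref{two} and \ref{rest}}\label{s4}

We use the following fact repeatedly. If $i\in I$, then $S_{i-1}$ has a density bounded by $Cn^{-3/2}$. Therefore
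\begin{equation}\label{flat}
\mbox{given $S'$ and $\xi_i,\xi_{i+1},\ldots$, the density of $x_{ij}$ is at most $Cn^{-3/2}$.}
\end{equation}

\subsection{Cycles of order two}

\noindent{\bf Proof of Lemma \ref{two} }
Set
\[
T=\sigma^{-2}n^{-1/2}\sum_{I\times J}G_{ij}^2,\qquad T_\epsilon=n^{-2}\sum_{I\times J}f_\epsilon(x_{ij}/\sqrt n).
\]
By Donsker's theorem $T_\epsilon$ converges, jointly with the paths, to the integral of $f_\epsilon(B_s-B'_t-z)$ over $[\delta,1-\delta]\times[0,1-\delta]$. It therefore suffices to show that
\begin{equation}\label{approx}
\lim_{\epsilon\to0}\lim_{n\to\infty}E(T-T_\epsilon)^2=0 .
\end{equation}

Both $T$ and $T_\epsilon$ have the form $n^{-1/2}\sum F(x_{ij},\xi_i,\xi'_j)$, with $F=g^2/\sigma^2$ or $F=f_{\epsilon\sqrt n}$. In both cases $0\le F(x,a,b)\le\bar F(x)$, where $\|\bar F\|_1+\|\bar F\|_\infty\le C$ for large $n$. Let $F_1,F_2$ be two such functions. We study
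\begin{equation}\label{pair}
E\big(F_1(x_{ij},\xi_i,\xi'_j)F_2(x_{i'j'},\xi_{i'},\xi'_{j'})\big),\qquad i\le i' .
\end{equation}

The difference $x_{i'j'}-x_{ij}$ has the law of $S_k$ with $k=|i-i'|+|j-j'|$. Use (\ref{flat}), and then apply (\ref{heat}) to the function $y\mapsto\int\bar F_1(x)\bar F_2(x+y)\,dx$. This shows that (\ref{pair}) is at most $Cn^{-3/2}(1+k)^{-3/2}$. Hence, for $\theta>0$ and large $n$, the terms with $\min(|i-i'|,|j-j'|)\le\theta n$ contribute at most $C\sqrt\theta$ to $E(T-T_\epsilon)^2$.

Consider one of the other terms. Given $S'$, $\xi_i$ and $\xi_{i'}$, the density of $(x_{ij},x_{i'j'})$ at $(x,x')$ is
\[
p_{i-1}(x+z_n+S'_{j-1})\,p_{i'-i-1}(x'-x+S'_{j'-1}-S'_{j-1}-\xi_i).
\]
By (\ref{local}) we can replace these densities by normal densities, and delete $\xi_i,\xi'_j,\xi'_{j'}$ from their arguments, with a uniform error $o(n^{-3})$. The four steps that appear in (\ref{pair}) can then be integrated separately. By (\ref{sigma}),
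\[
n^{3/2}EF_r(y\sqrt n,\xi_1,\xi_2)\,dy
\]
is a probability measure. It converges weakly to a measure $\nu_r$, which is $\delta_0$ in the first case and $f_\epsilon(y)\,dy$ in the second. So if $(i,i',j,j')/n\to(s,s',t,t')$, then $n^3$ times (\ref{pair}) converges to $\iint\Gamma\,d\nu_1\,d\nu_2$, where
\[
\Gamma(y,y')=E\big(q_s(y+z+B'_t)\,q_{s'-s}(y'-y+B'_{t'}-B'_t)\big).
\]

Letting $\theta\to0$, we see that $\lim_nE(T-T_\epsilon)^2$ is twice the integral, over $s<s'$ and $t,t'$, of
\[
\iint\Gamma(y,y')\,(\delta_0-f_\epsilon)(dy)\,(\delta_0-f_\epsilon)(dy').
\]
The function $\Gamma$ is continuous in $(y,y')$. Since $s\ge\delta$, it is bounded by $C(|s-s'|+|t-t'|)^{-3/2}$, which is integrable. Thus (\ref{approx}) follows by dominated convergence.\qed

\subsection{The remaining terms}

\noindent{\bf Proof of Lemma \ref{rest} }
Let $U_{ij}=\sum_{j'<j}G_{ij'}$. The variable in (\ref{r1}) is $2\sum_j\sum_iG_{ij}U_{ij}$. Given $S$, its terms are martingale differences in $j$. Hence its second moment is at most
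\begin{equation}\label{four}
C\sum_{j}\sum_{i\le i'}E\big(\phi(x_{ij})|U_{ij}|\,\phi(x_{i'j})|U_{i'j}|\big).
\end{equation}

Write $U_{ij}=U_j(x_{ij},\xi_i)$, where $U_j(x,a)$ is the Gauss integral of the segment $S'_{j-1}+[x,x+a]$ with the first $j-1$ edges of $S'$. Read backwards from $S'_{j-1}$, these edges again form a random walk. So for fixed $x$ and $a$, Lemma \ref{kernel} and (\ref{green1}) give
\begin{equation}\label{field}
EU_j(x,a)^2\le C\sum_kE\phi^2(x+S_k)\le C(1+|x|)^{-1}.
\end{equation}

Let $w(x)=(1+|x|)^{-5/2}$, and note that $|x_{ij}|\le Cn$. In (\ref{four}) we first use (\ref{flat}) to replace $x_{ij}$ by a variable of integration. We then take the expectation over $S'$, using the Cauchy--Schwarz inequality and (\ref{field}). For fixed $i,j$, the sum over $i'$ is at most
\[
Cn^{-3/2}\int_{|x|\le Cn}w(x)\sum_{k\ge0}Ew(x+S_k)\,dx\le Cn^{-3/2}\log n,
\]
by (\ref{green2}). Summing over $i$ and $j$ gives (\ref{r1}).

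By Burkholder's inequality, and then the Markov property of $S'$ with (\ref{green1}),
\[
ED_i^4\le CE\Big(\sum_j\phi^2(x_{ij})\Big)^2\le CE\sum_j\phi^2(x_{ij})\le Cn^{-1/2}.
\]
The last step uses (\ref{flat}). This is the first bound in (\ref{r2}).

Finally, split the sum $D_i$ according to whether $|x_{ij}|\le r$ or not. We bound the first part in $L^1$. The second part is still a sum of martingale differences, and we bound it in $L^2$. By (\ref{flat}),
\[
E|D_i|\le Cn^{-1/2}r+C(n^{-1/2}r^{-1})^{1/2}.
\]
Taking $r=n^{1/6}$ gives the second bound in (\ref{r2}).\qed

\section{Proof of Theorem \ref{t2}}\label{s5}

Let $m=2800$, and let $\mathcal G$ be the $\sigma$-field generated by the vertices $X_{mi},Y_{mi}$ with $mi\le n$. The next lemma is proved in Section \ref{s6}.

\begin{lemma}\label{char}
Suppose that $z_n=z_0$. For all large $n$ and all $|t|\le\pi$,
\[
E\big|E(e^{\ii t\Lk_n}\mid\mathcal G)\big|\le C(1+|t|n^{1/4})^{-3/2}.
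\]
\end{lemma}

\noindent{\bf Proof of Theorem \ref{t2} }
Let $\Phi_n$ be the value of $\Phi$ at the rescaled closed paths that interpolate the vertices $X_{mi}$ and $Y_{mi}$. It is $\mathcal G$ measurable, and it differs from $\Phi(X^{(n)},Y^{(n)})$ by $O(n^{-1/2})$. We may therefore use $\Phi_n$ in (\ref{llt}). Since $\Lk_n$ is an integer,
\[
n^{1/4}E(\Phi_n;\Lk_n=k)=\frac1{2\pi}\int_{|\lambda|\le\pi n^{1/4}}e^{-\ii\lambda k/n^{1/4}}E\big(\Phi_ne^{\ii\lambda\Lk_n/n^{1/4}}\big)\,d\lambda .
\]
By Theorem \ref{t1} the last expectation converges to $E(\Phi(W,W')e^{-\lambda^2\sigma^2\alpha/2})$. By Lemma \ref{char} it is bounded by $C(1+|\lambda|)^{-3/2}$. So the convergence holds in $L^1(d\lambda)$.

Taking $\Phi=1$ and integrating over $\lambda$ shows that $E(\alpha^{-1/2})<\infty$. Fubini's theorem then gives (\ref{llt}), uniformly in $k$.\qed

\section{Proof of Lemma \ref{char}}\label{s6}

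Consider two paths, each divided into {\em blocks} of $m$ edges. Block $i$ of the first runs from $x_i$ to $x_{i+1}$, and block $j$ of the second from $y_j$ to $y_{j+1}$. A block is {\em short} if its endpoints are at distance at most $1$. We call $(i,j)$ an {\em encounter} if both blocks are short and $100\le|x_i-y_j|\le101$. Let $N$ be the largest size of a family of encounters whose points $x_i$ are at mutual distances greater than $4m$.

We show that for the pair $X$, $Y+z_0$,
\begin{gather}
\big|E(e^{\ii t\Lk_n}\mid\mathcal G)\big|\le e^{-ct^2N},\qquad|t|\le\pi,\label{gain}\\
P(N\le s)\le C\Big(\frac{1+s}{\sqrt n}\Big)^{3/4},\qquad s\ge0.\label{tail}
\end{gather}
The lemma follows from these bounds, since for $0<|t|\le\pi$
\[
Ee^{-ct^2N}=\int_0^\infty P\big(N\le u/(ct^2)\big)e^{-u}\,du\le C(t^2\sqrt n)^{-3/4}.
\]

\subsection{Each encounter randomizes the linking number}

We resample the polygons near their encounters. Independent local moves are used for a similar purpose in \cite{EHLN2}.

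Choose, in a $\mathcal G$ measurable way, a family of $N$ encounters as above, and call their blocks $\beta_r,\beta'_r$, $1\le r\le N$. Condition on $\mathcal G$ and on all edges outside these blocks. The $2N$ blocks are then independent random walk bridges.

Let $\bar\beta_r,\bar\beta_r'$ be their chords. For $r\ne s$ the closed curves $\beta_r-\bar\beta_r$ and $\beta'_s-\bar\beta'_s$ lie in disjoint balls, so their Gauss integral is zero. By bilinearity, $G(\beta_r,\beta'_s)$ is a function of $\beta_r$ plus a function of $\beta'_s$. Consequently $\Lk_n$ is a constant plus a sum of independent variables
\[
L_r=G(\beta_r,\beta'_r)+u_r(\beta_r)+v_r(\beta'_r).
\]
Let $\widetilde\beta_r,\widetilde\beta'_r$ be independent copies of the two bridges. Two applications of the Cauchy--Schwarz inequality remove $u_r$ and $v_r$, and give
\begin{equation}\label{cs}
|Ee^{\ii tL_r}|^4\le E\cos\big(t\,G(\beta_r-\widetilde\beta_r,\beta'_r-\widetilde\beta'_r)\big).
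\end{equation}
So (\ref{gain}) follows if the Gauss integral in (\ref{cs}) equals $\pm1$ with a probability that is bounded below by an absolute constant.

Let $\gamma:[0,m]\to R^3$ be a closed curve of speed at most $1/4$, starting at the initial point of a short block. We claim that with probability at least $c$ the block stays within distance $10$ of $\gamma$ at all times. It is enough that, for each $k$, its vertex number $4k$ lies within distance $1$ of $\gamma(4k)$. Successive such vertices are at distance at most $3$. Since $p_4$ is bounded below on the ball of radius $3$, and $p_m$ is bounded above, the claim follows.

Let $x,y$ be the initial points of $\beta_r,\beta_r'$, and take two perpendicular planes containing them. In the first plane let $\gamma$ be the circle through $x$ with centre $y$. In the second let $\gamma'$ be the circle through $y$ with centre $x$. These circles have linking number $\pm1$, they are at distance $|x-y|\ge100$, and their lengths are less than $m/4$.

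By the claim, with probability at least $c^4$ the bridges $\beta_r,\beta'_r$ follow $\gamma,\gamma'$, while $\widetilde\beta_r,\widetilde\beta'_r$ follow the constant curves $x,y$. On this event the Gauss integral in (\ref{cs}) is $\pm1$, by homotopy invariance. This proves (\ref{gain}).

\subsection{There are many encounters}

It is essential that the exponent in (\ref{tail}) is larger than $1/2$. We obtain it by averaging over the position of an encounter, as is done for non-intersection probabilities in \cite[Chapter 3]{Law}.

Let $r=\lfloor n/m\rfloor-1$, and fix an integer $l$ with $lm>2m+|z_0|+200$. Let $\widehat X,\widehat Y$ be independent polygons with exactly $r+2l$ blocks, numbered cyclically from $0$. For $x\in R^3$ let $\widehat N(x)$ be the value of $N$ for the pair $\widehat X$, $\widehat Y+x$. For this pair let $\mu_i(x)$ be the number of encounters $(i',j')$ with $|x_{i'}-x_i|\le8m$.

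Every encounter has its point $x_i$ within $4m$ of that of a member of a largest separated family. Hence, for any $K$, at most $K\widehat N(x)$ encounters $(i,j)$ satisfy $\mu_i(x)\le K$. Therefore
\[
\sum_{i,j}1_{\{(i,j)\text{ is an encounter},\ \mu_i(x)\le K,\ \widehat N(x)\le s\}}\le Ks\,1_{\{\widehat N(x)\ge1\}}.
\]
Integrate over $x$ and take expectations. By Lemma \ref{walk}(iii) the right side gives at most $CKsn^{3/2}$. By cyclic invariance the $(r+2l)^2$ terms on the left give equal contributions. If $A$ is the event that both blocks numbered $0$ are short, we get
\begin{equation}\label{palm}
\int_{100\le|x|\le101}P\big(A,\ \mu_0(x)\le K,\ \widehat N(x)\le s\big)\,dx\le\frac{CKs}{\sqrt n}.
\end{equation}

We now compare with the original polygons. The {\em middle parts} of $X$ and $Y+z_0$ are their portions between the times $m$ and $mr$. The middle parts of $\widehat X$ and $\widehat Y+x$ are obtained by deleting their first $l+1$ and last $l$ blocks. All four have $r-1$ blocks. As reference measure take the unconditioned walk whose starting point is distributed according to Lebesgue measure.

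The middle part of $X$ has density $p_m(x_1)p_{n-mr}(x_r)/p_n(0)$, and that of $Y+z_0$ has a translate of this density. Both densities are at most $Cn^{3/2}$. Both vanish unless the two endpoints are within $2m+|z_0|$ of the origin. For such endpoints, and for $100\le|x|\le101$, the laws of the middle parts of $\widehat X$ and $\widehat Y+x$ on the event $A$ have densities at least $cn^{3/2}$. This is because $p_{lm}$ is bounded below on the ball of radius $2m+|z_0|+102$. Thus the joint law of the original middle parts is at most $C$ times that of the new ones on $A$.

Let $N_0$ be the value of $N$ for the two middle parts. Let $\nu$ be the total number of their vertices within $9m$ of the origin. The deleted blocks are bounded in number and lie in a fixed ball. Hence
\[
\widehat N(x)\le N_0+C,\qquad\mu_0(x)\le(\nu+C)^2 .
\]
By (\ref{palm}), for the original polygons and $K\ge1$,
\[
P(N_0\le s,\ \nu\le K)\le CK^2(1+s)/\sqrt n .
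\]
By Lemma \ref{walk}(iii) and (\ref{kac}), $E\nu^6\le C$. Since $N\ge N_0$,
\[
P(N\le s)\le CK^2(1+s)/\sqrt n+CK^{-6}.
\]
When $1+s\le\sqrt n$ we take $K=((1+s)/\sqrt n)^{-1/8}$ and obtain (\ref{tail}). Otherwise (\ref{tail}) is trivial.\qed

\section{Proof of Theorem \ref{t3}}\label{s7}

We need the known fact that Brownian paths that meet have positive intersection local time. For completeness we give a proof, which iterates a one-parameter martingale argument in the manner of Cairoli's inequality. Let $\alpha^T(z)$ be the intersection local time of $B$ and $B'+z$ over $[0,T]^2$.

\begin{lemma}\label{pos}
Almost surely, if $B_s=B'_t+z$ for some $s,t<T$, then $\alpha^T(z)>0$.
\end{lemma}

\Proof Let $\psi_\epsilon(x)=P(\alpha^\epsilon(x)>0)$. By scaling, $\psi_\epsilon(0)$ is positive and does not depend on $\epsilon$. By Blumenthal's zero--one law it equals $1$. Continuity in $L^2$ then gives $\psi_\epsilon(x)\to1$ as $x\to0$.

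Let $\mathcal F_s,\mathcal F'_t$ be the filtrations of $B,B'$, and let $A=\{\alpha^T(z)=0\}$. In what follows $s,t$ are rational. By the Markov property, for $s,t\le T-\epsilon$,
\[
P(A\mid\mathcal F_s\vee\mathcal F'_t)\le1-\psi_\epsilon(z+B'_t-B_s).
\]
So when the paths meet before time $T$, the infimum of the left side over $s,t\le T$ is zero.

A non-negative martingale has a positive infimum almost everywhere on the set where its terminal value is positive. Thus
\[
V=\inf_{t\le T}P(A\mid\mathcal F_T\vee\mathcal F'_t)
\]
is positive on $A$. Since $B$ and $B'$ are independent,
\[
P(A\mid\mathcal F_s\vee\mathcal F'_t)=E\big(P(A\mid\mathcal F_T\vee\mathcal F'_t)\mid\mathcal F_s\vee\mathcal F'_T\big)\ge E(V\mid\mathcal F_s\vee\mathcal F'_T).
\]
The infimum of the right side over $s\le T$ is positive on $\{V>0\}$, and therefore on $A$. So on $A$ the paths do not meet before time $T$.\qed

\noindent{\bf Proof of Theorem \ref{t3} }
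Points are polar and $z\ne0$. Hence $W_s=W'_t+z$ can hold only with $s,t\in(0,1)$. By absolute continuity on $[0,T]$ for $T<1$, Lemma \ref{pos} shows that $\alpha(z)>0$ almost surely on the event that the loops meet.

Take a version of (\ref{main}) in which the convergence is almost sure. If the loops meet, then $|\Lk_n|\to\infty$. If they are disjoint, then $\Lk_n=\Lk(W,W'+z)$ for all large $n$, by homotopy invariance. This proves (\ref{excl}).

By Lemma \ref{walk}(iii), $P(\Lk(X,Y+z\sqrt n)\ne0)\le C(1+|z|)^{-4}$. So (\ref{virial}) follows by dominated convergence. The limit is positive because $\int E\alpha(z)\,dz=1$.\qed

\section{Proof of Theorem \ref{t4}}\label{s8}

In this section $G_{ij}$, for $i<j$, is the Gauss integral of the $i$-th and $j$-th edges of a single path. Thus $\Wr_n=2\sum_{i<j}G_{ij}$. For the unconditioned walk,
\[
G_{ij}=g(S_{i-1}-S_{j-1},\xi_i,\xi_j)=-g(S_i-S_{j-1},-\xi_i,\xi_j).
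\]
This is a function of $\xi_i,\ldots,\xi_j$. By (\ref{centre}), its integral over $\xi_j$ vanishes, and so does its integral over $\xi_i$. Hence the $G_{ij}$ are orthogonal. By (\ref{heat}),
\begin{equation}\label{self}
EG_{ij}^2\le C(j-i)^{-3/2}.
\end{equation}
Since $G_{12}=0$, and $G_{13}\ne0$ almost surely, we get $0<\tau<\infty$.

For fixed $K$ the sequence $(\xi_i,2\sum_{k=1}^KG_{i,i+k})$ is stationary, bounded and $K$-dependent. It therefore satisfies the central limit theorem \cite{HR}. The $G_{ij}$ are unchanged when all steps are rotated together, so they are uncorrelated with the steps. By (\ref{self}), the terms with $j-i>K$ and $j\le k$ have total variance at most $Ck/\sqrt K$. Letting $K\to\infty$ we obtain
\[
k^{-1/2}\Big(S_k,\ 2\sum_{i<j\le k}G_{ij}\Big)\tolaw(B_1,\tau\eta)
\]
with independent components.

Take $k=\lceil(1-\delta)n\rceil$ with $\delta<1/5$, and use the density (\ref{rn}). We see that for the polygon $2n^{-1/2}\sum_{i<j\le k}G_{ij}$ converges in law to $\tau\sqrt{1-\delta}\,\eta$.

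Each remaining pair of edges has $j>k$. It lies either in the arc from $\lfloor n/2\rfloor$ to $n$, or in the arc that runs from $k$ through the base point to $\lfloor n/2\rfloor$. Lemma \ref{walk}(iii) applies to both arcs. By orthogonality and (\ref{self}), these pairs contribute a term with second moment at most $C\delta n$. Letting $\delta\to0$ gives the limit law. The same estimates show that $\Wr_n/\sqrt n$ is bounded in $L^2$, which gives the convergence of $E|\Wr_n|/\sqrt n$.\qed

\section{The constants}\label{s9}

\noindent{\bf Proof of (\ref{sigma}) }
The Fourier transform of $x/(4\pi|x|^3)$ is $-\ii\lambda/|\lambda|^2$. With $\chi(t)=\sin(t/2)/(t/2)$, it follows that
\[
|\widehat g(\lambda,a,b)|^2=\frac{(\lambda\cdot(a\times b))^2}{|\lambda|^4}\,\chi^2(\lambda\cdot a)\chi^2(\lambda\cdot b).
\]
Let $u,v$ be the cosines of the angles that $a,b$ make with $\lambda$, and let $\vartheta$ be the difference of their azimuths. Then
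\[
(\lambda\cdot(a\times b))^2=|\lambda|^2(1-u^2)(1-v^2)\sin^2\vartheta .
\]
For uniform $a,b$ the variables $u,v,\vartheta$ are independent and uniform. By Plancherel's theorem the left side of (\ref{sigma}) equals
\begin{equation}\label{plan}
\frac1{4\pi^2}\int_0^\infty\Big(\int_0^1(1-u^2)\chi^2(ru)\,du\Big)^2dr .
\end{equation}

The function $r\mapsto\chi^2(ru)$ is the Fourier transform of the triangular density $u^{-1}(1-|x|/u)_+$. Hence, for $0<v\le u$,
\[
\int_0^\infty\chi^2(ru)\chi^2(rv)\,dr=\frac\pi u\Big(1-\frac v{3u}\Big).
\]
Therefore (\ref{plan}) is
\begin{align*}
&\frac1{2\pi}\int_0^1\frac{1-u^2}{u}\int_0^u(1-v^2)\Big(1-\frac v{3u}\Big)dv\,du\\
&\qquad=\frac1{2\pi}\int_0^1(1-u^2)\Big(\frac56-\frac{u^2}4\Big)du=\frac{47}{180\pi}.
\end{align*}
\qed

To finish the proof of (\ref{second}) we compute
\[
E\alpha(0)=\Big(\frac3{2\pi}\Big)^{3/2}\int_0^1\!\int_0^1\big(s(1-s)+t(1-t)\big)^{-3/2}ds\,dt .
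\]
In polar coordinates about $(1/2,1/2)$ the double integral is
\[
8\int_0^{\pi/4}\Big(\frac{2\cos\vartheta}{\sqrt{1-2\sin^2\vartheta}}-\sqrt2\Big)d\vartheta=2\sqrt2\,\pi .
\]
Thus $E\alpha(0)=3\sqrt{3/\pi}$ and $\sigma^2E\alpha(0)=47\sqrt3/(60\pi^{3/2})$, which is approximately $0.244$.

\end{document}
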